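\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\HI}{\mathcal{HI}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IA}{IA}
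\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\BNS}{BNS}

\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\title[Johnson subgroups of the handlebody group]{The handlebody group meets every term of the Johnson filtration in a finitely generated subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in genus at least three the handlebody Johnson kernel is finitely generated, and so is the intersection of the handlebody group with every other term of the Johnson filtration. The bound on the genus is independent of the term and is sharp. The proof computes the Bieri--Neumann--Strebel invariant of the group of mapping classes of a handlebody that act trivially on its homology.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Let $V_g$ be an oriented handlebody of genus $g$. Put $\Sigma_g^0 \coloneqq \partial V_g$, and let $\Sigma_g^1$ be the complement in $\partial V_g$ of an open disk $\Delta$. For $b \in \{0,1\}$, the \emph{handlebody group} $\cH_g^b \leqslant \Mod(\Sigma_g^b)$ consists of the mapping classes that extend over $V_g$. Write $\pi \coloneqq \pi_1(\Sigma_g^b)$, and let $\gamma_1\pi = \pi$, $\gamma_{m+1}\pi = [\pi,\gamma_m\pi]$ be its lower central series. The $k$th term $\cI_g^b(k)$ of the \emph{Johnson filtration} is the kernel of the action of $\Mod(\Sigma_g^b)$ on $\pi/\gamma_{k+1}\pi$, which is an outer action if $b=0$. The groups
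\[
	\HI_g^b(k) \coloneqq \cH_g^b \cap \cI_g^b(k), \qquad k \geqslant 1,
\]
form a descending chain that begins with the \emph{handlebody Torelli group} $\HI_g^b(1)$ and the \emph{handlebody Johnson kernel} $\HI_g^b(2)$.

Finite generation of the Johnson filtration itself has a long history. The first term was treated by Johnson \cite{J}. Following work of Dimca and Papadima \cite{DP} and of Ershov and He \cite{EH}, Church, Ershov, and Putman \cite{CEP} showed that $\cI_g^b(2)$ is finitely generated for $g \geqslant 4$, and that $\cI_g^b(k)$ is finitely generated once $g$ exceeds a linear function of $k$. In genus three, Gaifullin \cite{G} obtained finite generation of the abelianization of the second term.

None of this passes formally to the handlebody group, which has infinite index in $\Mod(\Sigma_g^b)$. The group $\cH_g^b$ is finitely presented \cite{W}, but its twist group is not finitely generated for $g \geqslant 2$ \cite{Mc}. Habiro and Massuyeau \cite{HM} constructed a different filtration of Johnson type, inside the twist group, and proved that its terms are not finitely generated either. Pitsch \cite{P} and Omori \cite{O} gave infinite generating sets for $\HI_g^1(1)$. The handlebody Johnson kernel was studied by Faes \cite{Fa} and Holden \cite{Ho}. To our knowledge, for $k \geqslant 2$ there was no genus $g\geqslant 3$ in which $\HI_g^b(k)$, or even its abelianization, was known to be finitely generated. We settle the question for all terms at once.

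\begin{maintheorem} \label{theorem:A}
	For $g \geqslant 3$, $b \in \{0,1\}$, and every $k \geqslant 1$, the group $\HI_g^b(k)$ is finitely generated.
\end{maintheorem}

In genus two none of these groups is finitely generated, and in genus three none is finitely presented; see Section~\ref{section:LowGenus}. Theorem~\ref{theorem:A} is a special case of a result on the kernel $\cL_g^b$ of the action of $\cH_g^b$ on $H_1(V_g;\Z)$.

\begin{maintheorem} \label{theorem:B}
	For $g \geqslant 3$ and $b \in \{0,1\}$, every subgroup of $\cL_g^b$ that contains a term of the lower central series of $\cL_g^b$ is finitely generated.
\end{maintheorem}

The use of the Bieri--Neumann--Strebel invariant for such questions is due to Ershov and He \cite{EH}. We also use the idea of moving a character into general position by an arithmetic group, which comes from \cite{CEP}; compare the subgroup displacement property of \cite{G}.

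\subsection{The twist group}

Until the end of Section~\ref{section:Step2} we assume that $g \geqslant 3$ and $b = 1$, and we write $V$, $\Sigma$, $\cH$, $\cL$ without indices. A \emph{meridian} is a simple closed curve in $\Sigma$ that bounds a disk in $V$. A \emph{cut system} is a set of $g$ disjoint meridians with connected complement. Fix an oriented cut system $d_1,\ldots,d_g$, and let $x_1,\ldots,x_g$ be the dual basis of the free group $F_g = \pi_1(V)$. The same letters denote the resulting basis of $H \coloneqq H_1(V;\Z)$. The \emph{matrix} of an element of $\cH$ is its image in $\GL(H)$.

The map $\cH \to \Aut(F_g)$ is onto \cite{Gr}, and its kernel is the \emph{twist group} $\cT$, generated by the Dehn twists $T_c$ about meridians $c$ \cite{L}; see also \cite[\S 2.1]{O}. Hence there is an exact sequence
\begin{equation} \label{eq:Luft}
	1 \longrightarrow \cT \longrightarrow \cL \longrightarrow \IA_g \longrightarrow 1,
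\end{equation}
where $\IA_g$ is the kernel of $\Aut(F_g) \to \GL(H)$. By Magnus \cite{Ma}, $\IA_g$ is the normal closure in $\Aut(F_g)$ of the automorphism that conjugates $x_1$ by $x_2$ and fixes the other generators. Its abelianization is the $\GL(H)$-module $H^* \otimes \Lambda^2 H$; see \cite{Fo}. The class of an automorphism $f$ sends $x_i$ to the image of $f(x_i)x_i^{-1}$ in $\gamma_2F_g/\gamma_3F_g = \Lambda^2H$.

\subsection{Feet, arcs, and pushes}

Cutting $\Sigma$ along $d_1,\ldots,d_g$ gives a disk $\Omega$ with $2g$ holes, which we call \emph{feet}. The curve $d_i$ gives two feet of \emph{index} $i$. If one of them is $u$, the other is $\bar u$.

An \emph{arc} $pq$ is an embedded arc in $\Omega$ that joins distinct feet $p$ and $q$. The curve \emph{around} it is the boundary of a regular neighborhood of $p \cup pq \cup q$, and $T_{pq}$ is the twist about this curve. A \emph{triangle} consists of disjoint arcs $pq$, $qr$, $rp$ that cut off a disk from $\Omega$. A triangle determines a lantern relation \cite[\S 5.1]{FM} among seven twists: those about its three feet, those around its three arcs, and the one around the whole triangle. We often use the fact that a forest of feet and arcs does not disconnect $\Omega$, so further arcs can be drawn in its complement.

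Let $B$ be the image of $\Mod(\Omega)$ in $\Mod(\Sigma)$. This group is finitely generated, and it is generated by the twists $T_{d_i}$ and $T_{pq}$. All these are meridian twists. Every meridian is disjoint from some cut system and $\cH$ acts transitively on cut systems, so the $\cH$-conjugates of $B$ generate $\cT$.

We say that a mapping class \emph{fixes} $d_i$ if it preserves the oriented isotopy class of $d_i$. Cutting along $d_i$ and capping both new boundary components defines a homomorphism from the stabilizer of $d_i$ in $\cH$ to $\cH_{g-1}^1$. Denote its kernel by $P_i$, and put
\[
	N_i \coloneqq P_i \cap \cL.
\]
An element of $\cH$ that fixes $d_i$ commutes with $T_{d_i}$ and normalizes $P_i$ and $N_i$. In particular,
\begin{equation} \label{eq:Normal}
	e \in P_i,\quad z \in \cL,\quad z \text{ fixes } d_i \qquad\Longrightarrow\qquad eze^{-1} \in N_i\,z.
\end{equation}

For a foot $u$ of index $i$, let $\Sigma_u$ be the surface obtained by cutting $\Sigma$ along $d_i$ and capping $u$ alone. Pushing the cap along loops in $\Sigma_u$ gives elements of $P_i$, defined up to powers of $T_{d_i}$. We call them \emph{pushes of $u$}. They form a subgroup $P_u$ containing $T_{d_i}$. By the Birman exact sequence \cite[\S 4.2]{FM}, we have $P_u/\langle T_{d_i}\rangle \cong \pi_1(\Sigma_u)$ and $P_i = P_uP_{\bar u}$. If $r$ is a foot of index $j$, then $T_{ur}T_{d_j}^{-1}$ is a push of $u$ along a loop in $\Omega$ that encircles $r$. Therefore
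\begin{equation} \label{eq:BinN}
	B \subseteq \langle N_1,\ldots,N_g\rangle.
\end{equation}

\subsection{Slides} \label{section:Slides}

Let $u$ and $p$ be feet of distinct indices $i$ and $j$.

\begin{definition}
	Take disjoint arcs $up$ and $u\bar p$ that end at the same point of $d_j$. They form a simple loop in $\Sigma_u$. If $\beta$ and $\beta'$ are the boundary curves, in either order, of an annular neighborhood of this loop and the cap, then the push $T_\beta T_{\beta'}^{-1}$ is a \emph{slide of $u$ of type $(i,j)$}.
\end{definition}

A slide $s$ of type $(i,j)$ fixes every $d_l$ with $l \ne j$. It multiplies $x_i$ on one side by $x_j^{\pm1}$ and fixes the other generators of $F_g$, so its matrix is $x_i \mapsto x_i \pm x_j$. The inverse of a slide is a slide, and
\begin{equation} \label{eq:SlideImage}
	s(d_j) \text{ and } s^{-1}(d_j) \text{ are the curves around } up \text{ and } u\bar p, \text{ in some order.}
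\end{equation}

A \emph{star} at $u$ is a system of disjoint arcs joining $u$ to all the other feet.

\begin{lemma} \label{lemma:Generators}
	\textup{(i)} The twists $T_{d_1},\ldots,T_{d_g}$ and the twists around the arcs of a star at $u$ generate a group that contains all pushes of $u$ along loops in $\Omega$, and hence the twist $T_{ur}$ for every arc $ur$.

	\textup{(ii)} The group $P_u$ is generated by the pushes of $u$ along loops in $\Omega$ together with one arbitrarily chosen slide of $u$ of each type $(i,j)$, $j \ne i$.

	\textup{(iii)} The group $\cH$ is generated by slides and the stabilizer $S$ of the unoriented, unordered cut system $\{d_1,\ldots,d_g\}$.
\end{lemma}

\begin{proof}
	The loops determined by a star generate the fundamental group of $\Omega$ with $u$ capped. The surface $\Sigma_u$ is obtained from this planar surface by $g-1$ gluings, each of which adds one generator. This gives (i) and (ii).

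	Any two cut systems in $\partial V$ are related by isotopies and band sums, and an isotopy across $\Delta$ can be replaced by a sequence of band sums in $\Sigma$; see \cite[Proposition~2.4 and the proof of Proposition~7.1]{OS}. By \eqref{eq:SlideImage}, a cut system obtained from ours by one band sum is its image under a slide. This gives (iii); compare \cite{Su}.
\end{proof}

\begin{definition}
	Take an arc $u\bar u$, and let $R$ be a regular neighborhood of its union with $d_i$. This is a one-holed torus. Let $\Pi$ be a pair of pants outside $R$, bounded by $\partial R$, $\beta$, $\beta'$, that meets the cut system in a single subarc of $d_j$ joining $\beta$ to $\beta'$. Then $K = T_\beta T_{\beta'}^{-1}$ is a \emph{torus slide of type $(i,j)$} with \emph{support} $R \cup \Pi$.
\end{definition}

Thus $K$ pushes $R$ along a simple loop that crosses $d_j$ once. It lies in $N_i$, fixes every $d_l$ with $l \ne j$, conjugates $x_i$ by $x_j^{\pm1}$, and fixes the other generators of $F_g$. The support meets $\Omega$ in a strip that runs from $p$ to $\bar p$ and contains $u$ and $\bar u$. We record three consequences of this picture.

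\begin{enumerate}
	\item[(a)] In the strip one can draw two triangles $pu\bar u$ and $\bar pu\bar u$ with common side $u\bar u$; see Figure~\ref{figure:Arcs}. We call this the \emph{square} of $K$. Its four sides define slides $s$ of $u$ and $\bar s$ of $\bar u$ along disjoint parallel loops, and $K = s\bar s = \bar ss$. Conversely, the arcs of any slide $s$ of $u$, together with any arc $u\bar u$ disjoint from them, extend to a square.
	\item[(b)] By drawing parallel strips, we can include $K$ in a family of torus slides with pairwise disjoint supports, one of each type $(l,j)$, $l \ne j$.
	\item[(c)] A regular neighborhood $W(K)$ of $R \cup \Pi \cup d_j$ is a genus-two surface with one boundary component. It contains $d_i$ and $d_j$, its boundary lies in $\Omega$, and the curves $\beta$, $\beta'$, $\partial W(K)$ bound a pair of pants.
\end{enumerate}

\begin{definition}
	A \emph{slide commutator of index $i$} is a commutator $[s,t]$ of slides of the same foot $u$, of types $(i,j)$ and $(i,k)$ with $j \ne k$, such that their four arcs are disjoint and their loops do not cross at $u$.
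\end{definition}

Slide commutators of index $i$ lie in $N_i$.

\begin{figure}[t]
	\centering
	\begin{tikzpicture}[foot/.style={circle,draw,inner sep=0pt,minimum size=5.5mm,font=\small}]
		\begin{scope}
			\node[foot] (p) at (-1.3,0) {$p$}; \node[foot] (pb) at (1.3,0) {$\bar p$};
			\node[foot] (u) at (0,1.2) {$u$}; \node[foot] (ub) at (0,-1.2) {$\bar u$};
			\draw (u)--(p)--(ub)--(pb)--(u)--(ub);
		\end{scope}
		\begin{scope}[xshift=4.5cm]
			\node[foot] (u) at (0,0) {$u$}; \node[foot] (ub) at (-0.9,-1.2) {$\bar u$};
			\node[foot] (q) at (0.9,-1.2) {$q$}; \node[foot] (qb) at (1.4,0.3) {$\bar q$};
			\node[foot] (p) at (0,1.2) {$p$}; \node[foot] (pb) at (-1.4,0.3) {$\bar p$};
			\draw (p)--(u)--(pb); \draw (qb)--(u)--(q)--(ub)--(u);
		\end{scope}
		\begin{scope}[xshift=8.8cm]
			\node[foot] (u) at (0,1.2) {$u$}; \node[foot] (ub) at (0,-1.2) {$\bar u$};
			\node[foot] (p) at (-1,0) {$p$}; \node[foot] (pb) at (1,0) {$\bar p$};
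			\node[foot] (q) at (2.1,0) {$q$}; \node[foot] (qb) at (3.2,0) {$\bar q$};
			\draw (u)--(p)--(ub)--(pb)--(u)--(ub);
			\draw (u) to[bend left=12] (q); \draw (ub) to[bend right=12] (q);
			\draw (u) to[bend left=22] (qb); \draw (ub) to[bend right=22] (qb);
		\end{scope}
	\end{tikzpicture}
	\caption{Arcs in $\Omega$: a square, and the configurations used in Lemmas~\ref{lemma:Ni} and~\ref{lemma:Stabilizer}.}
	\label{figure:Arcs}
\end{figure}

\subsection{The Bieri--Neumann--Strebel invariant}

A \emph{character} of a finitely generated group $\Gamma$ is a homomorphism $\chi\colon\Gamma\to\R$. Let $\BNS(\Gamma)$ be the set of nonzero characters for which the vertices with $\chi \geqslant 0$ span a connected subgraph of the Cayley graph. This set is independent of the finite generating set, so it is invariant under $\Aut(\Gamma)$. See \cite{St} for this form of the definition.

\begin{theorem}[{\cite[Theorem~B1]{BNS}}] \label{theorem:BNS}
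	A subgroup $N$ with $[\Gamma,\Gamma] \leqslant N \leqslant \Gamma$ is finitely generated if and only if every nonzero character vanishing on $N$ lies in $\BNS(\Gamma)$.
\end{theorem}

\begin{theorem}[{\cite{Br}}] \label{theorem:Brown}
	If $\chi \ne 0$ and $\chi \notin \BNS(\Gamma)$, then $\Gamma$ acts isometrically on an $\R$-tree, with no invariant line, in such a way that each $x \in \Gamma$ has translation length $|\chi(x)|$.
\end{theorem}

An isometry of an $\R$-tree with positive translation length is called \emph{hyperbolic}. It preserves exactly one line, its \emph{axis}.

\subsection{Notation and plan of the proof}

We write $[x,y] = xyx^{-1}y^{-1}$. For a character $\chi$ of $\cL$ and $h \in \cH$, put $\chi^h(x) \coloneqq \chi(hxh^{-1})$. Theorem~\ref{theorem:B} is proved by descending the lower central series.

\textbf{Step \hyperref[section:Step1]{1}.} We show that $\cL$ is finitely generated and that $N_1,\ldots,N_g$ generate it.

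\textbf{Step \hyperref[section:Step2]{2}.} We show that $\BNS(\cL)$ contains every nonzero character, so that $[\cL,\cL]$ is finitely generated.

\textbf{Step \hyperref[section:Step3]{3}.} We show, for an arbitrary group, that finite generation of the first two terms of the lower central series implies finite generation of all of them.

\noindent
The closed case and Theorem~\ref{theorem:A} are deduced at the end of Section~\ref{section:Step3}.

\section{\texorpdfstring{Finite generation of $\cL$}{Finite generation of L}} \label{section:Step1}

Put $G \coloneqq \langle N_1,\ldots,N_g\rangle \leqslant \cL$. The goal of this section is the following statement.

\begin{proposition} \label{proposition:L}
	The group $G$ is finitely generated and equals $\cL$.
\end{proposition}

As in \cite{Ma} and \cite{J}, the point is that a finitely generated candidate subgroup is normal. We need three lemmas.

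\begin{lemma} \label{lemma:Ni}
	Let $u$ and $\bar u$ be the feet of index $i$. Let $B' \leqslant B$ be generated by $T_{d_1},\ldots,T_{d_g}$ and the twists around all arcs with an end on $u$ or $\bar u$. Let $E$ be generated by $B'$, the torus slides of all types $(i,j)$, and the slide commutators of index $i$. Then $N_i \subseteq E$.
\end{lemma}

\begin{proof}
	In this proof all slides are slides of $u$ or $\bar u$. We show that they normalize $E$. Fix a slide $s$, say of $u$, of type $(i,j)$ and with arcs $up$, $u\bar p$. Call $z \in E$ \emph{stable} if $szs^{-1} \in E$. The stable elements form a subgroup. Choose an arc $u\bar u$ disjoint from the arcs of $s$.

	\emph{The twist $T_{u\bar u}$ is stable.} Since $g \geqslant 3$, there is a foot $q$ of index $k \ne i,j$. Draw disjoint arcs $uq$ and $u\bar q$ that miss the three given arcs, so that $u\bar u$, $uq$, $u\bar q$ are consecutive at $u$; see the middle of Figure~\ref{figure:Arcs}. Let $t$ be the slide with arcs $uq$, $u\bar q$ for which $t(d_k)$ is the curve around $uq$. Then $m \coloneqq [s,t]$ is a slide commutator. Complete $uq$ and $u\bar u$ to a thin triangle, and let $c$ be the curve around its third side $q\bar u$. The loop of $t$ crosses $c$ once, on the arc $uq$, so $t(c)$ is the curve around the triangle. The lantern relation of the triangle thus involves
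	\[
		T_{d_i}\ \text{(twice)},\qquad T_{d_k},\qquad T_c,\qquad T_{t(d_k)},\qquad T_{t(c)},\qquad T_{u\bar u},
	\]
	and all these twists lie in $B'$. The slide $s$ preserves $d_i$, $d_k$, and $c$. Since $st = mts$, we also have
	\[
		s\bigl(t(d_k)\bigr) = m\bigl(t(d_k)\bigr),\qquad s\bigl(t(c)\bigr) = m\bigl(t(c)\bigr).
	\]
	As $m \in E$, all the listed twists other than $T_{u\bar u}$ are stable. By the lantern relation, so is $T_{u\bar u}$.

	\emph{Every element of $B'$ is stable.} Extend the arcs of $s$ and the arc $u\bar u$ to a square, and let $K = s\bar s \in E$ be its torus slide. Since $s = K\bar s^{-1}$, an element of $E$ that commutes with $s$ or with $\bar s$ is stable. This applies to $K$ and to $T_{d_l}$ for $l \ne j$. The twist $T_{d_j}$ is stable by \eqref{eq:SlideImage}. Choose the notation so that $s(d_j)$ is the curve around $up$. Then
	\[
		T_{up} = T_{s(d_j)},\qquad T_{\bar up} = T_{\bar s(d_j)},\qquad T_{u\bar p} = K^{-1}T_{\bar up}K,\qquad T_{\bar u\bar p} = K^{-1}T_{up}K,
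	\]
	and the twist around the triangle $pu\bar u$ is the stable element $KT_{d_j}K^{-1}$. The twist $T_{\bar up}$ is stable because $sT_{\bar up}s^{-1} = KT_{d_j}K^{-1}$. The lantern relation of $pu\bar u$ now shows that $T_{up}$ is stable, and hence so are $T_{u\bar p}$ and $T_{\bar u\bar p}$. Complete the three arcs at $u$ to a star by arcs outside the square. The twists around the new arcs commute with $\bar s$. Do the same at $\bar u$; there the new twists commute with $s$. Lemma~\ref{lemma:Generators}(i), applied to each of the two stars, proves the claim.

	\emph{A slide $s'$ with the same matrix as $s$ lies in $Es$.} If $s'$ is a slide of $u$, then its loop crosses $d_j$ in the same direction as that of $s$. Hence $s' = \omega s\omega'$ for pushes $\omega,\omega' \in B'$ along loops in $\Omega$, and $s' = \omega(s\omega's^{-1})s \in Es$. If $s'$ is a slide of $\bar u$, the same reasoning gives $s' \in E\bar s^{-1} = Es$. So to test the stability of an element we may replace $s$ by any slide with the same matrix.

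	\emph{The remaining generators of $E$ are stable.} Let $t\bar t$ be a torus slide of type $(i,k)$, written as in Section~\ref{section:Slides}(a). If $k = j$, replace $s$ by $t$ or $t^{-1}$, which commutes with $t\bar t$. If $k \ne j$, replace $s$ by a slide of the same foot as $t$ whose arcs lie outside the square of $t\bar t$. Then $s$ commutes with $\bar t$, and
	\[
		s(t\bar t)s^{-1} = [s,t]\,t\bar t \in E.
	\]
	Next consider a slide commutator formed from slides of a foot $v \in \{u,\bar u\}$. Its four arcs form a tree, so $s$ can be replaced by a slide of $\bar v$ whose loop misses them. Such a slide commutes with the slide commutator.

	We have shown that all slides normalize $E$. By Lemma~\ref{lemma:Generators}(ii), so does $P_i$. Modulo $E$, a slide depends only on its matrix, and any two slides commute. Therefore every element of $P_i$ lies in a coset $E\prod_{j \ne i}s_j^{n_j}$, where $s_j$ is a slide with matrix $x_i \mapsto x_i + x_j$. Since $E \subseteq \cL$, all $n_j$ vanish for an element of $N_i$.
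\end{proof}

Two slides of type $(i,j)$ with the same matrix differ by a left factor in $N_i \subseteq G$. In the next two proofs we may therefore replace the slide $e$ by any slide with the same matrix.

\begin{lemma} \label{lemma:ConjugateTorus}
	If $e$ is a slide and $z$ is a torus slide or an element of $B$, then $eze^{-1} \in G$.
\end{lemma}

\begin{proof}
	Note that $z \in G$, by \eqref{eq:BinN} in the second case. Let $e$ have type $(i,j)$. If $z$ fixes $d_i$, apply \eqref{eq:Normal}. Otherwise $z$ is a torus slide of some type $(l,i)$. If $l \ne j$, then $e$ fixes $d_l$ and so normalizes the group $N_l$, which contains $z$.

	It remains to treat the type $(j,i)$. Put $W \coloneqq W(z)$, and choose $e$ to be supported in $W$. Let $\widehat W$ be obtained by capping $\partial W$, and let $C$ be the kernel of $\Mod(W) \to \Mod(\widehat W)$, that is, the group of pushes of the cap. By Section~\ref{section:Slides}(c), the element $z$ is the push along a loop that crosses $d_i$ once and misses $d_j$. Conjugating $z$ by an element of $S$ that is supported in $W$ and exchanges $d_i$ with $d_j$ gives a torus slide $z'$. It is the push along a loop that crosses $d_j$ once and misses $d_i$. These two loops and the loops missing $d_i \cup d_j$ generate $\pi_1(\widehat W)$. Hence $C \subseteq \langle B,z,z'\rangle \subseteq G$. Since $C$ is normal in $\Mod(W)$, we get $eze^{-1} \in G$.
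\end{proof}

\begin{lemma} \label{lemma:ConjugateCommutator}
	If $e$ is a slide and $m$ is a slide commutator, then $eme^{-1} \in G$.
\end{lemma}

\begin{proof}
	Let $e$ have type $(i,j)$. As before, we may assume that $m$ has index $j$ and does not fix $d_i$. After inverting $m$ if necessary, $m = [t',t]$, where $t'$ and $t$ are slides of a foot $u$, of types $(j,i)$ and $(j,k)$ with $k \ne i,j$. Let $\ell'$ and $\ell$ be their loops in $\Sigma_u$.

	We first express $m$ through a torus slide. The loops do not cross at $u$, so $\ell$ is homotopic to a loop that runs along a short stem, around a simple closed curve $\ell_0$ disjoint from $\ell'$, and back along the stem. Let $R$ be a thin regular neighborhood of $\ell_0 \cup d_k$. Let $\beta$ be a parallel copy of $\ell'$ that crosses the stem once, and let $\beta'$ be the band sum of $\beta$ and $\partial R$ along the stem. The curve $\beta'$ misses the stem and $\ell_0$. Hence the torus slide $T_\beta T_{\beta'}^{-1}$, which has type $(k,i)$, conjugates $\ell$ by $(\ell')^{\pm1}$ in $\pi_1(\Sigma_u)$. Taking for $K$ this torus slide or its inverse, we obtain $t'tt'^{-1} \in \langle T_{d_j}\rangle KtK^{-1}$, and so
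	\[
		m \in \langle T_{d_j}\rangle\, K \cdot tK^{-1}t^{-1}.
	\]

	By Lemma~\ref{lemma:ConjugateTorus}, it suffices to prove that $hyh^{-1} \in G$, where
	\[
		h \coloneqq ete^{-1},\qquad y \coloneqq eK^{-1}e^{-1}.
	\]
	Choose $e$ with arcs disjoint from $R$. Then $y$ is again a push of $R$, along some loop in the complement of $R$. As in Lemma~\ref{lemma:Generators}(ii), such a push is a product of torus slides and elements of $B$. So it is enough to show that $hzh^{-1} \in G$ when $z$ is a torus slide or an element of $B$.

	Since $t$ fixes $d_i$, the commutator $[e,t]$ lies in $P_i$. Its matrix is $x_i \mapsto x_i \pm x_k$. Let $f$ be a slide of type $(i,k)$ with this matrix. Then $h = [e,t]t \in N_ift$. The matrices of $f$ and $t$ commute, so $[f,t] \in N_i$ and
	\[
		h \in N_i\,ft = N_i\,tf.
	\]
	The element $z$ fixes at least one of $d_i$ and $d_j$. If it fixes $d_i$, then $tzt^{-1}$ fixes $d_i$ and lies in $G$ by Lemma~\ref{lemma:ConjugateTorus}. Its conjugate by $f \in P_i$ lies in $G$ by \eqref{eq:Normal}. If $z$ fixes $d_j$, then $fzf^{-1}$ fixes $d_j$ and lies in $G$, and its conjugate by $t \in P_j$ lies in $G$ for the same reason. In both cases $hzh^{-1} \in G$.
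\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:L}]
	By \eqref{eq:BinN} and Lemma~\ref{lemma:Ni}, the group $G$ is generated by $B$, the torus slides, and the slide commutators. The last two kinds of elements are determined by systems of at most five disjoint arcs in $\Omega$ and a choice of directions. By the change of coordinates principle \cite[\S 1.3]{FM}, they form finitely many orbits under conjugation by $B$. Since $B$ is finitely generated, so is $G$.

	The group $S$ permutes the subgroups $N_i$, and slides normalize $G$ by Lemmas~\ref{lemma:ConjugateTorus} and~\ref{lemma:ConjugateCommutator}. By Lemma~\ref{lemma:Generators}(iii), $G$ is normal in $\cH$. It contains $B$, hence $\cT$. It contains the torus slides, so it maps onto $\IA_g$ by the theorem of Magnus. Now \eqref{eq:Luft} gives $G = \cL$.
\end{proof}

\section{\texorpdfstring{Finite generation of $[\cL,\cL]$}{Finite generation of [L,L]}} \label{section:Step2}

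By Theorem~\ref{theorem:BNS}, the group $[\cL,\cL]$ is finitely generated once we prove the following.

\begin{proposition} \label{proposition:BNS}
	Every nonzero character of $\cL$ lies in $\BNS(\cL)$.
\end{proposition}

The argument depends on whether the character vanishes on $\cT$.

\subsection{Characters that are nonzero on the twist group}

Let $A$ be the kernel of $H_1(\Sigma;\Z) \to H$. It has the basis $a_i \coloneqq [d_i]$, and the intersection form identifies it with $H^*$. Thus $\cH$ maps onto $\GL(A)$ with kernel $\cL$. The group $\cH$ is transitive on oriented nonseparating meridians. The stabilizer of $d_1$ maps onto the stabilizer of $a_1$, because the latter is generated by the images of slides of types $(i,j)$ with $j \ne 1$ and by the sign change of $a_g$. It follows that each primitive vector $a \in A$ determines a single $\cL$-conjugacy class of meridian twists, the same for $a$ and $-a$. We let $T(a)$ denote any member of this class.

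\begin{lemma} \label{lemma:TwistGroup}
	The twists $T(a_i)$ and $T(a_i + a_j)$, $i \ne j$, normally generate $\cT$ in $\cL$.
\end{lemma}

\begin{proof}
	Let $\cT'$ be their normal closure in $\cL$. Call a primitive vector $a$ \emph{good} if $T(a) \in \cT'$, and call a basis \emph{good} if its vectors and their pairwise sums are good. If a triple $(a,b,c)$ is part of a basis of $A$, then a suitable $\cH$-translate of a triangle gives a lantern relation among meridians with classes
	\[
		a,\quad b,\quad c,\quad a+b,\quad a+c,\quad b+c,\quad a+b+c.
	\]
	So if six of these vectors are good, the seventh is good too.

	Let $a$, $b$, $c$ be distinct members of a good basis. Applying this rule successively to
	\[
		(a,b,c),\qquad (a,\,b+c,\,-b),\qquad (a+b,\,b+c,\,-b),\qquad (a+b,\,b,\,c),
	\]
	we find that $a+b+c$, $a-b$, $a+2b+c$, and $a+2b$ are good. Hence the basis stays good when $b$ is replaced by $-b$, and also when $a$ is replaced by $a+b$. These moves connect all bases, so $\cT'$ contains every twist about a nonseparating meridian.

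	In the lantern relation of a triangle $qu\bar u$, the only separating curve is the one around $u\bar u$. Thus $B$ is contained in the group generated by the twists about nonseparating meridians. The same then holds for all conjugates of $B$, and $\cT' = \cT$.
\end{proof}

\begin{lemma} \label{lemma:TwistCharacters}
	A character $\chi$ of $\cL$ that is nonzero on $\cT$ lies in $\BNS(\cL)$.
\end{lemma}

\begin{proof}
	An element $f \in \cL$ acts trivially on both $A$ and $H$. So $f \mapsto f_* - 1$ is a homomorphism from $\cL$ to $\Hom(H,A) = A \otimes A$. Up to a common sign, it sends $T(a)$ to $a \otimes a$. Consequently, for every real quadratic form $Q$ on $A$ there is a character $\chi_Q$ with $\chi_Q(T(a)) = Q(a)$ for all primitive $a$, and $\chi_0 = 0$. Choose $Q$ so that $\chi_Q$ agrees with $\chi$ on all $T(a_i)$ and $T(a_i+a_j)$. By Lemma~\ref{lemma:TwistGroup}, they agree on $\cT$. In particular, $Q \ne 0$.

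	The functions $\varphi \mapsto Q(\varphi a_i)$ are nonzero polynomials on the irreducible variety $\SL_g(\mathbb C)$, in which $\SL_g(\Z)$ is Zariski dense. Hence there is $h \in \cH$ with $\chi^h(T_{d_i}) \ne 0$ for all $i$. Suppose that $\cL$ acts on an $\R$-tree with translation lengths $|\chi^h|$. The twists $T_{d_i}$ are hyperbolic and commute, so they have a common axis. The group $N_i$ centralizes $T_{d_i}$ and therefore preserves this axis. By Proposition~\ref{proposition:L}, so does $\cL$. Theorem~\ref{theorem:Brown} shows that $\chi^h$, and hence $\chi$, lies in $\BNS(\cL)$.
\end{proof}

\subsection{Characters that vanish on the twist group}

Fix a nonzero character $\chi$ that vanishes on $\cT$. By \eqref{eq:Luft}, it factors through $H^* \otimes \Lambda^2H$. In this module, a torus slide of type $(i,j)$ and a slide commutator of index $i$ have classes
\begin{equation} \label{eq:Classes}
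	\pm\kappa_{ij} \coloneqq \pm\, x_i^* \otimes (x_i \wedge x_j) \qquad\text{and}\qquad \pm\, x_i^* \otimes (x_j \wedge x_k),
\end{equation}
respectively, where $i$, $j$, $k$ are distinct.

Call $x \in \cL$ \emph{visible} if $\chi^h(x) \ne 0$ for some $h \in \cH$. This depends only on the $\GL(H)$-orbit of the class of $x$. Every torus slide is visible, since its $\cH$-conjugates generate $\cL$ modulo $\cT$. Slide commutators are either all visible or all invisible.

\begin{lemma} \label{lemma:Displacement}
	For every finite set $X$ of visible elements there is $h \in \cH$ such that $\chi^h(x) \ne 0$ for all $x \in X$.
\end{lemma}

\begin{proof}
	For visible $x$, the value $\chi^h(x)$ is given by a nonzero regular function on $\GL_g(\mathbb C)$, evaluated at the matrix of $h$. This function is homogeneous under scalar matrices, so it is nonzero on $\SL_g(\mathbb C)$. By irreducibility and Zariski density, the product of finitely many such functions is nonzero at some point of $\SL_g(\Z)$.
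\end{proof}

The next definition allows us to postpone the choice of $h$ until the end of the argument.

\begin{definition}
	Visible elements $x$ and $y$ are \emph{coaxial} if there is a finite set $X$ of visible elements, containing $x$ and $y$, with the following property: whenever $\cL$ acts isometrically on an $\R$-tree and all elements of $X$ are hyperbolic, $x$ and $y$ have the same axis.
\end{definition}

This is an equivalence relation, and it is invariant under conjugation by $\cH$. Let $\cG(x) \leqslant \cH$ be the stabilizer of the equivalence class of $x$. It contains the centralizer of every element coaxial with $x$. Moreover,
\begin{equation} \label{eq:Coaxial}
	\text{every visible element } y \in \cG(x) \text{ is coaxial with } x.
\end{equation}
To see this, add $y$ to a set $X$ that works for $x$ and $yxy^{-1}$. In any action as in the definition, the hyperbolic element $y$ then preserves the axis of $x$, which must be its own axis. In particular, commuting visible elements are coaxial.

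\begin{lemma} \label{lemma:Stabilizer}
	If $K$ is a torus slide of type $(i,j)$, then $P_i \subseteq \cG(K)$.
\end{lemma}

\begin{proof}
	Put $\cG \coloneqq \cG(K)$, and let $u$ be either foot of index $i$. By Lemma~\ref{lemma:Generators} and \eqref{eq:SlideImage}, the inclusion $P_u \subseteq \cG$ follows once we find a star at $u$ such that $\cG$ contains
	\begin{itemize}
		\item the twists $T_{d_1},\ldots,T_{d_g}$ and the twist around the arc $u\bar u$ of the star;
		\item for each $l \ne i$, a slide whose arcs are the two arcs of the star ending at the feet of index $l$.
	\end{itemize}

	\emph{Suppose first that slide commutators are visible.} Write $K = s\bar s$ using its square. Take a foot $q$ of index $k \ne i,j$, and draw disjoint arcs $uq$, $u\bar q$, $\bar uq$, $\bar u\bar q$ outside the square, as on the right of Figure~\ref{figure:Arcs}. They define slides $t$ of $u$ and $\bar t$ of $\bar u$, which we direct so that $t\bar t \in \cL$. Then $t\bar t$ conjugates $x_i$ by $x_k^{\pm1}$ and fixes the other generators, so it is visible.

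	The loops of $s$ and $t$ are disjoint from those of $\bar s$ and $\bar t$, so $s$ and $t$ commute with $\bar s$ and $\bar t$. The slide commutators $m \coloneqq [s,t]$ and $\bar m \coloneqq [\bar s,\bar t]$ are therefore coaxial, and $\cG(m)$ contains $s$, $t$, $\bar s$, $\bar t$. By \eqref{eq:Coaxial}, the four elements
	\[
		m,\qquad \bar m,\qquad K = s\bar s,\qquad t\bar t
	\]
	are coaxial. Hence $\cG$ contains their centralizers. The twists $T_{u\bar u}$ and $T_{d_l}$, $l \ne j$, commute with $K$, while $T_{d_j}$ commutes with $t\bar t$. Every region of $\Omega$ cut out by our arcs is adjacent to $u$, so the five arcs at $u$ extend to a star without creating intersections. The slides defined by this star commute with $\bar m$, as required.

	\emph{Suppose now that slide commutators are invisible.} For distinct indices $a$, $b$, $c$, the element
	\[
		(x_a^* - x_b^*) \otimes \bigl((x_a + x_b) \wedge x_c\bigr) = \kappa_{ac} - \kappa_{bc} + x_a^* \otimes (x_b \wedge x_c) - x_b^* \otimes (x_a \wedge x_c)
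	\]
	lies in the $\GL(H)$-orbit of $x_a^* \otimes (x_b \wedge x_c)$. By \eqref{eq:Classes}, every $\chi^h$ thus takes equal values on $\kappa_{ac}$ and $\kappa_{bc}$. So an element of $\cL$ with class $\pm(\kappa_{ac} + \kappa_{bc})$ is visible.

	Let $K'$ be any torus slide, say of type $(a,b)$. Push the whole subsurface $W(K')$ along a simple loop that meets the cut system once, in $d_c$. This push belongs to $\cL$, conjugates $x_a$ and $x_b$ by $x_c^{\pm1}$, and fixes the other generators. It is therefore visible. It commutes with everything supported in $W(K')$, including $K'$. Hence
	\begin{equation} \label{eq:GenusTwo}
		\cG(K') \text{ contains every element of } \cH \text{ supported in } W(K').
	\end{equation}

	Choose a torus slide $K_j$ of type $(j,i)$ supported in $W(K)$. By \eqref{eq:GenusTwo} and \eqref{eq:Coaxial}, it is coaxial with $K$. Using Section~\ref{section:Slides}(b), include $K_j$ in a family of torus slides $K_l$ of types $(l,i)$, $l \ne i$, with disjoint supports. All of them are coaxial with $K$, so $\cG$ contains every element of $\cH$ supported in some $W(K_l)$. The supports meet $\Omega$ in disjoint strips running from $u$ to $\bar u$, and the $l$th strip contains the feet of index $l$. Join $u$ to these feet inside the $l$th strip, and to $\bar u$ inside the $j$th strip. For the resulting star, each of the required twists and slides is supported in some $W(K_l)$.
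\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:BNS}]
	By Lemma~\ref{lemma:TwistCharacters}, only the character $\chi$ fixed above remains. Let $K$ be a torus slide of type $(1,2)$. For each $l \ne 2$, it commutes with a torus slide of type $(l,2)$, so $P_l \subseteq \cG(K)$ by Lemma~\ref{lemma:Stabilizer}. A torus slide of type $(1,3)$ lies in $P_1$ and is thus coaxial with $K$ by \eqref{eq:Coaxial}. It commutes with a torus slide of type $(2,3)$, so $P_2 \subseteq \cG(K)$ as well. Proposition~\ref{proposition:L} gives $\cL \subseteq \cG(K)$.

	Let $f_1,\ldots,f_r$ generate $\cL$. Each $f_nKf_n^{-1}$ is coaxial with $K$. Let $X$ be the union of the $r$ finite sets provided by the definition, and choose $h$ for $X$ as in Lemma~\ref{lemma:Displacement}. In an action of $\cL$ on an $\R$-tree with translation lengths $|\chi^h|$, all elements of $X$ are hyperbolic. So every $f_n$ preserves the axis of $K$. By Theorem~\ref{theorem:Brown}, the character $\chi^h$ lies in $\BNS(\cL)$, and therefore so does $\chi$.
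\end{proof}

\section{Finite generation of the deeper terms} \label{section:Step3}

The last step involves no topology.

\begin{proposition} \label{proposition:LCS}
	If $\Gamma$ and $[\Gamma,\Gamma]$ are finitely generated, then so is every subgroup of $\Gamma$ that contains some $\gamma_m\Gamma$.
\end{proposition}

The proof compares the linear growth of the word length of $[x^n,y^n]$ with the quadratic growth of an invariant character on it.

\begin{lemma} \label{lemma:Distortion}
	Let $N$ be a finitely generated normal subgroup of a group $\Gamma$, and let $\chi$ be a character of $N$ invariant under conjugation by $\Gamma$. Suppose that $x,y \in \Gamma$ satisfy $[x,y] \in N$ and $\chi([x,y]) \ne 0$. Then $\chi \in \BNS(N)$.
\end{lemma}

\begin{proof}
	Fix a finite symmetric generating set of $N$. Define the \emph{height} of an edge path in the Cayley graph as the minimum of $\chi$ on its vertices. For $v \in N$, let $\mu(v) \leqslant 0$ be the supremum of the heights of the paths from $1$ to $v$.

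	Let $z$ be one of $x^{\pm1}$, $y^{\pm1}$. For each generator of $N$, fix a word representing its conjugate by $z$. Substituting these words turns a path from $1$ to $v$ into a path from $1$ to $zvz^{-1}$. Since $\chi$ is invariant, the height drops by at most a constant. Thus there is $C > 0$ such that
	\begin{equation} \label{eq:Lipschitz}
		\mu(zvz^{-1}) \geqslant \mu(v) - C,\qquad v \in N,\quad z \in \{x^{\pm1},y^{\pm1}\}.
	\end{equation}

	After exchanging $x$ and $y$, we may assume that $\chi([x,y]) > 0$. The element $w \coloneqq [x^n,y^n]$ is a product of $n^2$ conjugates of $[x,y]$, so $w \in N$ and $\chi(w) = n^2\chi([x,y])$. Fix $n$ with $\chi(w) > 4nC$. Let $v \in N$ satisfy $\chi(v) \geqslant 0$. Consider paths that go from $1$ to $w$, then to $w(w^{-1}vw) = vw$, and then back to $v$ along a translate of the first part. They show that
	\[
		\mu(v) \geqslant \min\bigl\{\mu(w),\ \chi(w) + \mu(w^{-1}vw)\bigr\}.
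	\]
	By \eqref{eq:Lipschitz}, the second entry is at least $\chi(w) + \mu(v) - 4nC$, which exceeds $\mu(v)$. Therefore
	\begin{equation} \label{eq:Uniform}
		\mu(v) \geqslant \mu(w) \quad\text{whenever } \chi(v) \geqslant 0.
	\end{equation}

	Finally, take a generator $a$ with $\chi(a) > 0$ and a positive integer $l$ with $l\chi(a) + \mu(w) > 0$. If $\chi(v) \geqslant 0$, then \eqref{eq:Uniform}, applied to $a^{-l}va^l$, gives a path of positive height from $a^l$ to $va^l$. Joining its ends to $1$ and to $v$ by $a$-edges gives a path of nonnegative height from $1$ to $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:LCS}]
	Suppose that $m \geqslant 2$ and that $N = \gamma_m\Gamma$ is finitely generated. A nonzero character of $N$ vanishing on $\gamma_{m+1}\Gamma$ is $\Gamma$-invariant. It is nonzero on some commutator $[x,y]$ with $x \in \Gamma$ and $y \in \gamma_{m-1}\Gamma$, since these commutators generate $N$. By Lemma~\ref{lemma:Distortion} and Theorem~\ref{theorem:BNS}, the group $\gamma_{m+1}\Gamma$ is finitely generated. By induction, all terms are finitely generated. It remains to recall that every subgroup of the finitely generated nilpotent group $\Gamma/\gamma_m\Gamma$ is finitely generated.
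\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:B}]
	The groups $\cL_g^1$ and $[\cL_g^1,\cL_g^1]$ are finitely generated by Sections~\ref{section:Step1} and~\ref{section:Step2}. Capping the boundary maps them onto $\cL_g^0$ and $[\cL_g^0,\cL_g^0]$. Apply Proposition~\ref{proposition:LCS} to $\Gamma = \cL_g^b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:A}]
	Clearly $\HI_g^b(k) \leqslant \cL_g^b$, so it suffices to show that $\HI_g^b(k)$ contains some $\gamma_m\cL_g^b$. Let $b = 1$. The group $\cL_g^1$ acts trivially on $A$ and on $H_1(\Sigma_g^1;\Z)/A$. Each $\gamma_l\pi/\gamma_{l+1}\pi$ is an equivariant quotient of $H_1(\Sigma_g^1;\Z)^{\otimes l}$, so it has a finite invariant filtration with trivial action on the factors. Thus $\cL_g^1$ acts trivially on the factors of a finite invariant series of normal subgroups of $\pi/\gamma_{k+1}\pi$. By Kaloujnine's theorem, a group of automorphisms with this property is nilpotent; see \cite{Ha}. Hence $\gamma_m\cL_g^1 \subseteq \HI_g^1(k)$ for some $m$. Capping the boundary gives $\gamma_m\cL_g^0 \subseteq \HI_g^0(k)$.
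\end{proof}

By \eqref{eq:Luft}, the conclusion of Theorem~\ref{theorem:B} also holds for the quotient $\IA_g$, $g \geqslant 3$.

\section{The cases of genus two and three} \label{section:LowGenus}

We finish by showing that Theorem~\ref{theorem:A} cannot be strengthened in low genus.

\begin{proposition}
	Let $b \in \{0,1\}$ and $k \geqslant 1$. Then $\HI_2^b(k)$ is not finitely generated, and $\HI_3^b(k)$ is not finitely presented.
\end{proposition}

\begin{proof}
	In every genus, $\cL_g^1/\HI_g^1(1)$ embeds in $A \otimes A$, and the Johnson homomorphism embeds $\HI_g^1(l)/\HI_g^1(l+1)$ in the finitely generated abelian group $\Hom(\pi/\gamma_2\pi,\gamma_{l+1}\pi/\gamma_{l+2}\pi)$. So $\cL_g^1/\HI_g^1(k)$ is polycyclic, as is its quotient $\cL_g^0/\HI_g^0(k)$. If $\HI_g^b(k)$ is finitely generated or finitely presented, then $\cL_g^b$ therefore has the same property.

	Since $\Out(F_2) \cong \GL_2(\Z)$, the group $\cL_2^0$ is the twist group of $V_2$. It is not finitely generated \cite{Mc}, and neither is $\cL_2^1$, which maps onto it.

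	By Lemma~\ref{lemma:TwistGroup}, the group $\IA_3$ is the quotient of $\cL_3^1$ by finitely many relations. Likewise, the image of $\IA_3$ in $\Out(F_3)$ is the quotient of $\cL_3^0$ by finitely many relations, and the kernel of the map from $\IA_3$ to this image is $F_3$. If either $\cL_3^1$ or $\cL_3^0$ were finitely presented, then $\IA_3$ would be finitely presented. This contradicts the theorem of Krsti\'c and McCool \cite{KM}.
\end{proof}

\end{document}
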